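\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\N}{\mathbb N}
\newcommand{\PP}{\mathbb P}
\newcommand{\kk}{\mathbf k}
\newcommand{\eps}{\varepsilon}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\dist}{\operatorname{dist}}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{rem}{Remark}[section]

\title[Conservation of the radius of analyticity]{Conservation of the radius of analyticity and almost periodicity for typical small solutions of the dispersion-generalized periodic KdV equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the long-time behavior of analytic solutions to
\[\partial_tu-\partial_x|D_x|^\alpha u+u\partial_xu=0,\qquad x\in\T,\quad\alpha>2.\]
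The known lower bounds for their radius of spatial analyticity tend to zero as $|t|\to\infty$. We prove that for most small analytic data the radius is exactly constant. Outside a set of relative measure $\eps^{1/100}$, every datum in an analytic ball of radius $\eps$ lies on an invariant torus on which all Fourier modes are excited, and the solution is almost periodic. The equation contains no external parameters. The result holds for the fifth-order KdV equation $\alpha=4$, for all $\alpha$ near $4$, for all $\alpha>2$ near $2$, and for every other $\alpha>2$ at which an explicit matrix has no null vector in $\ell^2$.

\medskip

The proof combines a normal form reduction ordered from high to low frequencies, a virial estimate that replaces the invertibility of the twist matrix, and a KAM iteration with different weights on positive and negative frequencies.
\end{abstract}

\maketitle

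\section{Introduction}

\subsection{Problem setting}
Consider the dispersion-generalized Korteweg--de Vries equation
\begin{equation}\label{eq}
\partial_tu-\partial_x|D_x|^\alpha u+u\partial_xu=0,\qquad u(0)=u_0,
\end{equation}
for real-valued $u$ on $\T=\R/2\pi\Z$. The case $\alpha=2$ is the completely integrable KdV equation, and $\alpha=4$ is the fifth-order KdV, or Kawahara, equation. For $\alpha>2$ the equation is Hamiltonian but is not expected to be integrable. By Galilean invariance we may assume that $u$ has mean zero. The radius of analyticity and the Gevrey norms of a real function $f$ are
\[\operatorname{rad}f:=\liminf_{k\to+\infty}\frac1k\log\frac1{|\widehat f(k)|},\qquad \|f\|_{G^{\sigma,s}}^2:=\sum_ke^{2\sigma|k|}\langle k\rangle^{2s}|\widehat f(k)|^2.\]

Lower bounds for $\operatorname{rad}u(t)$ go back to Kato and Masuda \cite{KM}. For KdV on the line, algebraic bounds were proved in \cite{BGK,SS,HW}. For \eqref{eq}, Himonas, Kalisch, and Selberg \cite{HKS} obtained the rate $|t|^{-\max\{1,4/\alpha\}}$, and Ahn and Kwak \cite{AK} recently obtained $|t|^{-1}$ for every $\alpha\ge2$ by a normal form reduction of the Gevrey energy. For $\alpha=2$, Kappeler and P\"oschel \cite{KaP} proved a time-independent lower bound using integrability. This raises the question whether the radius really decays once integrability is lost. An almost conservation law cannot decide it, because its error accumulates.

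\medskip

Bounds for all times would follow if the solution lay on an analytic invariant torus. The finite-dimensional tori of classical KAM theory, such as those of Kuksin and P\"oschel \cite{KuP}, carry only exceptional data. Infinite-dimensional tori were first constructed for equations with infinitely many external parameters \cite{B96,P02,B05}. For a Schr\"odinger equation with a random convolution potential, Biasco, Corsi, Gentile, and Procesi \cite{BCGP} showed that such tori carry a large set of Gevrey data. Without external parameters, infinite-dimensional tori supported on sparse sets of modes were found by Bernier, Gr\'ebert, and Robert \cite{BGR} for Schr\"odinger equations, by Wu and Yuan \cite{WY} for a perturbed modified KdV equation, and by Huang \cite{Hu} for generalized Benjamin--Ono equations. Bernier and Procesi \cite{BP} removed the sparsity assumption in the Schr\"odinger case. For typical data of a fixed non-integrable equation, the results we know of give stability for long but finite times \cite{BFG,BG}. The typicality of almost periodic solutions is singled out as a main open problem in \cite{BGR}.

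\subsection{Main result}
Fix $\sigma>0$ and $s>1$, and set
\[a_k:=\eps|k|^{-s}e^{-\sigma|k|},\qquad \mathcal B_\eps:=\{u_0\text{ real}:\ \widehat u_0(0)=0,\ |\widehat u_0(k)|\le a_k\text{ for }k\ge1\}.\]
Let $\PP$ be the normalized Lebesgue measure on $\mathcal B_\eps$. Thus the $\widehat u_0(k)$, $k\ge1$, are independent and uniformly distributed on their discs. With $p:=\alpha+1$, define for $k,l>0$
\begin{equation}\label{B}
B(k,l):=(kl)^{\alpha/2}\left[\frac{k+l}{(k+l)^p-k^p-l^p}-\left(\frac{k^p-l^p}{k-l}-|k-l|^\alpha\right)^{-1}\right],
\end{equation}
extended by continuity to $k=l$. The \emph{twist matrix} is
\[Q_{kl}:=D_\alpha\mathbf 1_{k=l}+B(k,l),\qquad k,l\ge1,\qquad D_\alpha:=\frac1p-\frac1{2^p-2}>0.\]
Its rows belong to $\ell^2$.

\begin{thm}\label{main}
There is an open set $\mathcal A\subset(2,\infty)$, containing $4$ and an interval $(2,\alpha_0)$, with the following property. Let $\alpha\in\mathcal A$, or let $\alpha>2$ be any exponent for which $Qv=0$ has no nonzero solution $v\in\ell^2$. Let $\sigma>0$, $s>1$, and $\delta:=(\alpha-2)/4$. If $\eps$ is sufficiently small, then for all $u_0$ in a subset of $\mathcal B_\eps$ of probability at least $1-\eps^{1/100}$, the solution to \eqref{eq} satisfies the following.
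\begin{enumerate}
\item For every $t\in\R$, $\operatorname{rad}u(t)=\sigma$. Moreover, $\sup_{t\in\R}\|u(t)\|_{G^{\sigma,s'}}\lesssim_{s'}\eps$ for $s'<s-1/2$.
\item There are rationally independent real numbers $(\nu_k)_{k\ge1}$ such that
\[\sup_{t\in\R}|\widehat u(t,k)-e^{i\nu_kt}\widehat u_0(k)|\le\eps^{1/30}k^{-1-\delta}a_k,\qquad k\ge1.\]
\item There is a continuous injective map $U:\T^\N\to G^{\sigma,0}$ with $u(t)=U(\nu t)$. In particular, $u$ is almost periodic.
\end{enumerate}
\end{thm}

\begin{rem}
The bounds of \cite{HKS,AK} hold for all data, while Theorem \ref{main} concerns most small data. We claim nothing about the exceptional set. We expect the theorem to hold for every $\alpha>2$, but we prove it unconditionally only for $\alpha\in\mathcal A$. The restriction on $\alpha$ enters only through Proposition \ref{twist}.
\end{rem}

We describe the proof. As in \cite{KuP}, the frequencies are adjusted through the actions $I_k=|\widehat u(k)|^2$. The action $I_k$ moves them by only about $e^{-2\sigma k}$. Thus a resonance among modes above $n$ produces a divisor of size $e^{-2\sigma n}$, which in the usual schemes costs a fixed fraction of the analytic radius at every step. By translation invariance, however, the whole exponential weight can be placed on the positive frequencies. Convexity of the dispersion relation forces such a resonance to contain three positive frequencies above $n$, or two above $2n$. We shrink the domains according to the weight $\sigma\min\{2k,(8n+2k)/5,12n/5\}$, for which both configurations have size $e^{-4.8\sigma n}$. This is smaller than the square of the divisor, and an iteration of Arnold's type \cite{Ar} converges with no loss of radius. We write monomials in terms of actions and unpaired factors, following Bourgain \cite{B05}.

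The second difficulty is that $Q$ is not a perturbation of its diagonal. Its entries are homogeneous of degree zero, so it is unbounded on $\ell^2$, and for $\alpha=4$ it is indefinite. We do not invert it. We commute it with a discrete generator of dilations, in the spirit of Mourre \cite{Mo}, and obtain a lower bound with a loss of weights.

This loss requires strong decay of the higher-order corrections to $Q$. The idea of preparing a KAM iteration by a regularizing normal form comes from \cite{BGR}. We obtain the required decay by eliminating interactions from high to low frequencies, an ordering familiar from the renormalization of Hamiltonians in physics \cite{GW}.

\subsection*{Paper organization}
Section \ref{s2} contains notation and elementary estimates. The normal form is constructed in Section \ref{s3}, and the twist estimate is proved in Section \ref{s4}. Section \ref{s5} carries out the iteration, and Section \ref{s6} completes the proof of Theorem \ref{main}.

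\section{Preliminaries}\label{s2}

Constants may depend on $\alpha,\sigma,s$. Put
\[\beta:=\frac{\alpha-\delta}2,\qquad\lambda:=\frac{3\beta-1}2,\qquad\theta:=\min\left\{\frac\delta5,\frac12\right\}.\]
Then $1<\beta<\lambda<\alpha-1-\delta$ and $2\beta=\alpha/2+1+\delta$.

Let $X$ be the space of complex sequences $(u_k)_{k\ne0}$ with norm $\sup|k|^se^{\sigma|k|}|u_k|$. Since $s>1$, convolution is bounded on $X$. Write $u^*_k:=\overline{u_{-k}}$. A sequence is real if $u=u^*$, and a Hamiltonian $F$ is real if $F(u^*)=\overline{F(u)}$. With $I_k:=u_ku_{-k}$ for $k\ge1$, equation \eqref{eq} reads $\dot u_k=\{u_k,H\}$, where
\[H=H_2-\frac16\sum_{k_1+k_2+k_3=0}u_{k_1}u_{k_2}u_{k_3},\qquad H_2=\sum_{k\ge1}k^\alpha I_k,\qquad\{F,G\}=\sum_{k\ne0}ik\,\partial_{u_k}F\,\partial_{u_{-k}}G.\]
We write $\ad_\chi F:=\{F,\chi\}$ and, for functions of the actions, $\partial_k:=\partial/\partial I_k$.

Let $\Gamma_q$ be the set of $\kk\in(\Z\setminus\{0\})^q$ with zero sum. For $\kk\in\Gamma_q$, let $\mu_1\ge\dots\ge\mu_q$ be the moduli of the entries, let $S$ be the sum of the positive entries, and set
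\[b:=S-\mu_1,\qquad\Omega:=\sum_ik_i|k_i|^\alpha.\]
A \emph{harmonic} is a finitely supported integer sequence $\ell=(\ell_k)_{k\ge1}$. Put $u^\ell:=\prod_ku_k^{\ell_k^+}u_{-k}^{\ell_k^-}$ and $|\ell|:=\sum|\ell_k|$. Let $K(\ell)$ be the largest $k$ with $\ell_k\ne0$, and $K(0):=0$. Each monomial is uniquely the product of some $u^\ell$ and of actions, and we call $\ell$ its harmonic. We call $\ell$ \emph{balanced} if $\sum k\ell_k=0$. For balanced $\ell\ne0$, the indices of the factors of $u^\ell$, called the entries of $\ell$, form an element of $\Gamma_{|\ell|}$. This defines $S(\ell)$ and $b(\ell)$.

\begin{lem}[Lower bounds for the phase]\label{phase}
Let $\kk\in\Gamma_q$ and $K=\mu_1$. Suppose that $K$ is an entry, and that the largest modulus of a negative entry is $K-d$ with $d\ge1$.
\begin{enumerate}
\item If $d\ge b$ or $K^\alpha\ge2(2b)^p$, then $\Omega\ge K^\alpha d/2$ and $\mu_3\le b+d$.
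\item If at most two entries are positive, then $\Omega\gtrsim K^{\alpha-1}$.
\end{enumerate}
In both cases $S\le2K$, and hence $\Omega\gtrsim S$.
\end{lem}

\begin{proof}
After removing $K$ and $-(K-d)$, the positive entries sum to $b$ and the negative entries to $-(b+d)$. This bounds $\mu_3$. If $d\ge b$, the negative entries contribute at most $(K-d)^\alpha(K+d)\le K^\alpha(K-d)$ to $-\Omega$. If $d<b$, they contribute at most $(K-d)^p+(2b)^p$. This proves (1).

In (2), the positive entries contribute $K^p+b^p$, and $0\le b\le K$. If $b\le K-2$, convexity bounds the negative contribution by $(K-1)^p+(b+1)^p$. Hence $\Omega\ge K^p-2(K-1)^p+(K-2)^p$. If $b\ge K-1$, then $\Omega\ge K^p+(K-1)^\alpha b-(K-1)^\alpha(K+b)\ge K^\alpha$.
\end{proof}

\begin{lem}\label{kernel}
Let $x:=\min\{k/l,l/k\}$. The kernel $B$ is $C^2$, symmetric, homogeneous of degree zero, and vanishes when $\alpha=2$. Locally uniformly in $\alpha\ge2$,
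\[\left|\frac{\partial^jB}{\partial k^j}\right|\lesssim\frac{x^{\alpha/2}}{k^j}\quad(0\le j\le2),\qquad\left|\frac{\partial^3B}{\partial k^3}\right|\lesssim\frac{x^{\alpha/2}}{k^3}\left(1+\frac k{|k-l|}\right).\]
\end{lem}

\begin{proof}
Let $\phi(x):=((1+x)^p-1)/x$ and $\Theta(x,y):=(1+x)/(\phi(x)-y)$. Then
\[B(1,x)=x^{\alpha/2}\,\frac{\Theta(x,x^\alpha)-\Theta(-x,x^\alpha)}x,\]
and the fraction is an analytic function of $(x,x^\alpha)$ near $x=0$. Near $x=1$, formula \eqref{B} is an analytic function of $(x,|1-x|^\alpha)$. The denominators do not vanish in between. The bounds follow by differentiation.
\end{proof}

We next introduce the norms for the iteration. For $K\ge1$, put
\[\varpi_K(k):=\min\{1,K/k\}^{2\beta},\qquad\|J\|_K:=\Big(\sum_{k\ge1}\big(\varpi_K(k)|J_k|\big)^{1/2}\Big)^2,\qquad\|J\|_*:=\Big(\sum_{k\ge1}|J_k|^{1/2}\Big)^2.\]
These quantities are homogeneous and their square roots are subadditive. Also, $\|J\|_K$ increases with $K$ and is at most $\|J\|_*$. We write $\dist_K$ and $\dist_*$ accordingly. A function of the actions is called holomorphic if it is continuous and holomorphic on complex lines.

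Fix $N\ge1$, $\rho>0$, a set $\Xi$ of real action vectors (the centers), and radii $R=(R_k)_{k\ne0}$. For a series $F=\sum_\ell u^\ell f_\ell(I)$ with holomorphic coefficients, define
\begin{equation}\label{norm}
\|F\|:=\sum_\ell R^\ell\sup\big\{|f_\ell(I)|:\ \dist_{\max\{N,K(\ell)\}}(I,\Xi)<\rho\big\}.
\end{equation}
We call $F$ \emph{low} if only harmonics with $K(\ell)\le N$ occur. The flow of a low Hamiltonian fixes the actions $I_k$, $k>N$, and is a finite-dimensional Hamiltonian flow in the remaining variables with these actions as parameters. The usual identities for brackets and flows will be used for such series. They hold for finitely supported $u$ and extend by continuity and absolute convergence.

\begin{lem}[Lie series]\label{lie}
Suppose that $\rho\le R_kR_{-k}$ and $|I_k|\le R_kR_{-k}/4$ whenever $k\le N$ and $\dist_N(I,\Xi)<\rho$. Let $0<t\le1/2$, and let $\|\cdot\|'$ be the norm \eqref{norm} with $(1-t)R$ and $\rho/16$ in place of $R$ and $\rho$. If $\chi$ is low, then
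\[\|\ad_\chi^mF\|'\le m!\,\big(CN^3t^{-2}\rho^{-1}\|\chi\|\big)^m\|F\|,\qquad m\ge1.\]
\end{lem}

\begin{proof}
For $K(\ell')\le N$ we have
\[\{u^\ell f,u^{\ell'}g\}=u^\ell u^{\ell'}\sum_{k\ge1}ik\Big[\ell_kf\partial_kg-\ell'_kg\partial_kf+\big(\ell_k^+\ell_k'^-
-\ell_k^-\ell_k'^+\big)\frac{fg}{I_k}\Big].\]
The product $u^\ell u^{\ell'}$ is $u^{\ell+\ell'}$ times actions of index at most $N$, and these include $I_k$ whenever the last term is nonzero. Moreover, $\max\{N,K(\ell+\ell')\}=\max\{N,K(\ell)\}$.

For $y\in[1/2,1]$, define an intermediate norm $\|\cdot\|_{(y)}$ as follows. The radii are $(1-yt)R$. The domain is the $\rho/16$-neighborhood of $\Xi$, enlarged by a polydisc of radius $(1-y)\rho/(16N^2)$ in the coordinates $k\le N$. It lies in the $\rho/4$-neighborhood, so Cauchy's estimate gives $k|\partial_kg|\le4k\varpi_N(k)\rho^{-1}\sup|g|\le4N\rho^{-1}\sup|g|$ there, for every $k$. Passing from $y$ to $y+\eta$, a derivative $\partial_kf$ with $k\le N$ costs $16N^2/(\rho\eta)$, and the factor $|\ell|$ costs $C/(t\eta)$. The factor $|\ell'|$ costs $C/t$, since $\chi$ is measured with the radii $R$. Finally, $|I_k|\le(1-yt)^2R_kR_{-k}$ for $k\le N$. Hence
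\[\|\{F,\chi\}\|_{(y+\eta)}\le CN^3t^{-2}\rho^{-1}\eta^{-1}\|\chi\|\,\|F\|_{(y)}.\]
Apply this $m$ times with $\eta=1/(2m)$.
\end{proof}

\section{Normal form reduction}\label{s3}

Homogeneous polynomials are written as $\sum_{\kk\in\Gamma_q}F(\kk)u_{k_1}\cdots u_{k_q}$ with symmetric coefficients.

\begin{prop}\label{nf}
Let $\alpha>2$. There is a real symplectic analytic diffeomorphism $\Psi$ near $0$ in $X$ such that
\begin{equation}\label{psi}
|\Psi^{\pm1}(u)_k-u_k|\lesssim\eps|k|^{-1-\delta}a_k\qquad\text{for }\|u\|_X\le7\eps,
\end{equation}
and $H^*:=H\circ\Psi$ is the sum of $H_2$ and terms of degree $q\ge4$ with the following properties. Here $\ell$ is the harmonic of $u_{k_1}\cdots u_{k_q}$.
\begin{enumerate}
\item[(a)] The quartic terms with $\ell=0$ sum to $-\frac12\sum_{k,l\ge1}(kl)^{-\alpha/2}Q_{kl}I_kI_l$.
\item[(b)] If $N\ge\max\{1,K(\ell)\}$, then $|H^*(\kk)|\le C^q\prod_{i=1}^{q-2}\min\{1,N/\mu_i\}^\beta$.
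\item[(c)] If $K=K(\ell)$ is sufficiently large and $H^*(\kk)\ne0$, then $S(\kk)\ge K+K^\theta$ or $q\ge K^\theta$.
\end{enumerate}
The map $\Psi$ sends solutions for $H^*$ with $\sup_t\|u(t)\|_X\le7\eps$ to solutions of \eqref{eq}.
\end{prop}

\begin{proof}
\emph{Step 1: construction.} Call $\kk$ \emph{removable} if only one of $\pm\mu_1$ is an entry, $b\le\mu_1^\theta$, and $2(2b)^p\le\mu_1^\alpha$. The last condition follows from the preceding one when $\mu_1$ is large. Every $\kk\in\Gamma_3$ is removable.

We treat the dyadic numbers $L\ge1$ in decreasing order and, for each $L$, the degrees $3\le q\le\max\{3,L^\theta\}$ in increasing order. At step $(L,q)$ the Hamiltonian is $H_2+F+W$, where the monomials of $F$ have $\mu_1\le L$ and those of $W$ have $\mu_1>L$. Let $P$ consist of the removable terms of $F$ of degree $q$ with $\mu_1>L/2$. Set $\chi(\kk):=P(\kk)/(i\Omega)$, so that $\{H_2,\chi\}=-P$. Composition with the time-one flow of $\chi$ replaces $W$ by $e^{\ad_\chi}W$ and $F$ by
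\begin{equation}\label{new}
F-P+\sum_{m\ge1}\Big(\frac{\ad_\chi^mF}{m!}-\frac{\ad_\chi^mP}{(m+1)!}\Big).
\end{equation}
Lemma \ref{phase} gives
\begin{equation}\label{chi}
\mu_3|\chi(\kk)|\lesssim L^{\theta-\alpha}|P(\kk)|.
\end{equation}

A bracket of two monomials deletes an entry $k$ from one and $-k$ from the other, joins the remaining entries, and contributes the factor $ik$. Here $|k|\le L$. The value of $S$ for the result is at least that of either factor. Consequently, if we truncate $H$ to $|k|\le L_*$ and start at $L=L_*$, each coefficient at each step is independent of $L_*$ once $L_*$ is large. This defines the procedure, and it suffices to prove Step 2 uniformly in $L_*$.

A step of degree $q$ creates only terms of higher degree. After block $L$, entries of modulus greater than $L/2$ are never changed, and neither $S$ nor the degree can decrease. This proves (c) when only one of $\pm\mu_1$ is an entry. If both are entries, then $S(\kk)\ge\mu_1+S(\ell)\ge2K$.

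Quartic terms with $\ell=0$ arise only from the bracket of a cubic monomial with its conjugate in $\frac12\{P,\chi\}$. For $k<l$, the triple $(k,l,-k-l)$ and its conjugate give
\[\frac{kI_lI_{k+l}+lI_kI_{k+l}-(k+l)I_kI_l}{(k+l)^p-k^p-l^p}.\]
For $k=l$ they give $(kI_kI_{2k}-\frac k2I_k^2)/((2^p-2)k^p)$. Summation yields (a).

\emph{Step 2: bounds for $F$.} Let $[\,\cdot\,]$ be a weighted supremum of coefficients, and put $|V|_r:=\sum_{q'\ge3}r^{q'-3}[V_{q'}]$, where $V_{q'}$ is the part of $V$ of degree $q'$. Suppose that $|\ad_\chi V_{q'}|_r\le\zeta q'|V_{q'}|_r$ for all homogeneous $V_{q'}$, and that $q\zeta\le1/2$. Then
\begin{equation}\label{series}
\sum_{m\ge0}\frac{|\ad_\chi^mV_{q'}|_r}{m!}\le(1-q\zeta)^{-q'/q}|V_{q'}|_r\le e^{2\zeta q'}|V_{q'}|_r,\qquad|e^{\ad_\chi}V|_{re^{-2\zeta}}\le e^{6\zeta}|V|_r.
\end{equation}

For polynomials with $\mu_1\le L$ take $[V]:=\sup\mu_4|V(\kk)|$, with $\mu_4:=1$ on $\Gamma_3$. Consider a bracket which deletes $\pm k$, and let $x\le L$ be the value of $\mu_4$ for the result. Of its four largest entries, either two come from $\chi$ or three come from $V$. Thus $\mu_3(\chi)\mu_4(V)\ge\min\{|k|,x\}$, and therefore $|k|x\le L\mu_3(\chi)\mu_4(V)$. It follows that
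\[[\ad_\chi V_{q'}]\le qq'L\,[V_{q'}]\sup\mu_3|\chi(\kk)|.\]
By \eqref{chi}, as long as $|F|_r\le1$ we may take $\zeta=CqL^{1+\theta-\alpha}r$. The norm of \eqref{new} at radius $re^{-2\zeta}$ is then at most $e^{Cq\zeta}|F|_r$.

Start with $r=cL_*^\lambda$ and $|F|_r\le1/6$. Multiply $r$ by $e^{-2\zeta}$ at each step, and by $2^{-\lambda}$ between blocks. The sum of $q\zeta$ over all steps is at most $Cc\sum_LL^{4\theta-\delta}\lesssim c$. For small $c$ we therefore keep $r\ge cL^\lambda/2$ and $|F|_r\le1$. Throughout block $L$, this gives
\begin{equation}\label{active}
\mu_4|F(\kk)|\le(cL^\lambda/2)^{3-q'}\quad(\kk\in\Gamma_{q'}),\qquad|\chi(\kk)|\lesssim L^{\theta-\alpha}(cL^\lambda/2)^{3-q}.
\end{equation}

\emph{Step 3: proof of (b).} Fix $N$ and put $\mathfrak w(\kk):=\prod_{i\le q'-2}\max\{1,\mu_i/N\}^\beta$ on $\Gamma_{q'}$. During block $L$, let $[V]$ now be the supremum of $\mathfrak w|V(\kk)|$ over the monomials with $K(\ell)\le\max\{L,N\}$. This class and its complement are both preserved by $\ad_\chi$, and the class shrinks as $L$ decreases.

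Let $W_M$ be the part of $F$ with $\mu_1>M/2$ at the end of block $M$. We claim that $[(W_M)_{q'}]\le C^{q'}$ when block $M/2$ begins. If $\mu_1\le N$, then $\mathfrak w=1$ and \eqref{active} applies. Otherwise $K(\ell)<\mu_1$, so both $\pm\mu_1$ are entries. If $q'=4$, this forces $\ell=0$, and the coefficient is $O(\mu_1^{-\alpha})$ by (a) and Lemma \ref{kernel}. If $q'=5$, the other three entries sum to zero, so $\mu_3\le2\mu_4$. For all $q'\ge5$ we thus have
\[\mathfrak w/\mu_4\le2M^{\beta(q'-2)-1}\le2M^{\lambda(q'-3)},\]
and the claim follows from \eqref{active}.

Consider now a bracket in a later block $L$, which deletes an entry $k$ from a monomial in the class. Entries of modulus greater than $\max\{L,N\}$ cancel in pairs, so at least two entries have modulus at most $\max\{L,N\}$. Replacing $k$ by one entry of $\chi$ multiplies $\mathfrak w$ by at most $(L/|k|)^\beta$. Adjoining each of the other $q-2$ entries multiplies it by at most $L^\beta$. Together with the factor $|k|$, the total cost is at most $L^{\beta(q-1)}$. By \eqref{active} and $\beta<\lambda$, we may use \eqref{series} with $\zeta=CqL^{\theta-\delta}r$ for $r\le c/2$. The sum of $q\zeta$ over all steps is $O(r)$. Starting from a small fixed $r$, we conclude that the image of $W_M$ under all later steps satisfies the bound in (b), uniformly in $M$ and $N$. This image is the part of $H^*-H_2$ with $M/2<\mu_1\le M$.

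\emph{Step 4: the map.} By \eqref{active} and the convolution bound, on $\|u\|_X\le8\eps$ the $k$th component of the vector field of $\chi$ is at most $L^{-1-\delta}(C\eps)^{q-2}a_k$. It vanishes for $|k|>L$. Let $\Psi_L$ be the composition of the flows in block $L$. The maps $\Psi_L\circ\Psi_{L/2}\circ\dots\circ\Psi_1$ and their inverses satisfy \eqref{psi}. They are uniformly Lipschitz by Cauchy's estimate, so they converge uniformly. The limit $\Psi$ is symplectic, and $H\circ\Psi$ has the coefficients constructed above. The same holds with $\sigma/2$ in place of $\sigma$. In that space $H$ is analytic and the solutions in the statement are $C^1$ in time, so $\Psi$ carries one Hamiltonian equation to the other.
\end{proof}

\section{The twist estimate}\label{s4}

On sequences $(v_k)_{k\ge1}$, with $v_0:=0$, define the antisymmetric matrix
\[(Av)_k:=\tfrac12\big[(k+\tfrac12)v_{k+1}-(k-\tfrac12)v_{k-1}\big].\]
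Set $E:=AB-BA-B$. For real finitely supported $v$ we have the virial identity
\begin{equation}\label{virial}
\langle(2A+1)v,Qv\rangle=D_\alpha\|v\|_{\ell^2}^2-\langle Ev,v\rangle.
\end{equation}

\begin{lem}\label{HS}
The matrix $E$ is Hilbert--Schmidt. The set $\mathcal A:=\{\alpha>2:\|E\|_{HS}<D_\alpha\}$ is open and contains $4$ and an interval $(2,\alpha_0)$.
\end{lem}

\begin{proof}
By Euler's identity, $E_{kl}=e(k,l)+e(l,k)$, where
\[e(k,l):=(AB)_{kl}-k\frac{\partial B}{\partial k}(k,l)-\frac12B(k,l).\]
Lemma \ref{kernel} gives $|e(k,l)|\lesssim k^{-1}(1+|k-l|)^{-1}$, locally uniformly in $\alpha\ge2$. For $k=1$ this is immediate. For $k\ge2$, use Taylor's formula to second order if $|k-l|\le1$ and to third order otherwise. By dominated convergence, $E$ depends continuously on $\alpha\ge2$ in the Hilbert--Schmidt norm. Since $E=0$ for $\alpha=2$, it remains to treat $\alpha=4$.

In that case $D_4=1/6$ and
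\[B(k,l)=-\frac2{15}\cdot\frac{3k^2l^2}{k^4+k^2l^2+l^4}=-\frac2{15}\sum_z\frac{r_zl}{k-zl},\qquad z\in\{e^{\pm i\pi/3},e^{\pm2i\pi/3}\},\quad|r_z|=\frac{\sqrt3}2.\]
Write $E=-\frac2{15}\widetilde E$. A direct computation gives
\[e(k,l)=\frac2{15}\sum_z\frac{r_zl(k+zl)}{2(k-zl)^2((k-zl)^2-1)}.\]
Let $N_\pm:=k^2\pm kl+l^2$ and $m:=\max\{k,l\}$. We have $(k+l)^2\le\min\{4N_-,\frac43N_+\}$, $N_-\le N_+\le3N_-$, and $N_-\ge\frac34m^2$. For $m\ge5$ it follows that
\[|\widetilde E_{kl}|\le\frac{\sqrt3}2(k+l)\left[\frac{\sqrt{N_+}}{N_-(N_--1)}+\frac{\sqrt{N_-}}{N_+(N_+-1)}\right]\le\frac3{N_--1}+\frac1{N_+-1}\le\frac{5.23}{m^2}.\]
Since $\sum_{m\ge5}(2m-1)m^{-4}<0.0453$, these entries contribute less than $1.24$ to $\|\widetilde E\|_{HS}^2$. The remaining entries are rational numbers, computed from $E=AB-BA-B$. To within $10^{-4}$, they are
\[(\widetilde E_{kl})_{k,l\le4}=\begin{pmatrix}-0.1429&-0.2005&-0.0943&-0.0073\\-0.2005&0.1729&-0.0346&-0.0908\\-0.0943&-0.0346&0.1134&0.0189\\-0.0073&-0.0908&0.0189&0.0720\end{pmatrix}.\]
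Their squares sum to less than $0.19$. Hence $\|E\|_{HS}<\frac2{15}\cdot\frac65<\frac16$.
\end{proof}

Only actions of index at most about $n$ will be large enough to serve as parameters. The next estimate therefore uses only the corresponding rows of $Q$.

\begin{prop}\label{twist}
Let $\alpha$ be as in Theorem \ref{main}. There is $\eta>0$ such that the following holds for all large $n$. Let $\ell$ be a harmonic with $\ell_k\ne0$ for some $k\le n$ and $\sum_{k>n}|\ell_k|\le4n^{1/5}$. Put $v_k:=k^{1-\alpha/2}\ell_k$. Then there is $m\le n+\sqrt n$ such that
\[|(Qv)_m|\ge\eta\,m^{-1-\delta}\sum_kk^{-1-\delta}|v_k|.\]
\end{prop}

\begin{proof}
Suppose that the conclusion fails along a sequence with $n\to\infty$ and $\eta\to0$. Choose consecutive integers $M-1,M\in(n,n+\sqrt n]$ at which $\ell$ vanishes. Split $v=v'+v''$ into the parts with $k\le M$ and $k>M$. Let $T\le M-2$ be the largest index in the support of $v'$, and put
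\[Z:=\sum_{l>M}l^{-\alpha/2}|v_l|\le4n^{1/5}n^{1-\alpha},\qquad Y:=T^{(1+\alpha)/2}Z.\]
Since $\ell_T$ is a nonzero integer, $|v_T|\ge T^{1-\alpha/2}$. As $T\le2n$, this implies
\begin{equation}\label{Y}
Y\lesssim n^{1/5}(T/n)^{\alpha-1}T^{1/2}|v_T|\lesssim n^{-3/10}T|v_T|,\qquad\sum_{l>M}l^{-1-\delta}|v_l|\lesssim|v_T|.
\end{equation}
Rescale $v$, and with it $Z$ and $Y$, so that $\|v'\|_{\ell^2}=1$. With $f:=Qv$ and $w:=Bv$, we then have
\begin{equation}\label{fw}
|f_k|\lesssim\eta k^{-1-\delta},\qquad D_\alpha v'_k=f_k-w_k\qquad(k\le M).
\end{equation}

Write $\nabla w_k:=w_{k+1}-w_k$ and $\Delta w_k:=w_{k+1}-2w_k+w_{k-1}$. For $2\le k\le T+1$, Lemma \ref{kernel} gives
\begin{equation}\label{dw}
k|\Delta w_k|\lesssim\sum_l\frac{|v'_l|}{\max\{k,l\}}+k^{\alpha/2-1}Z.
\end{equation}
Taking the second difference of \eqref{fw} at $k=T+1$, we obtain $T|v_T|\lesssim1+Y$. By \eqref{Y}, $Y\lesssim n^{-3/10}$.

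By \eqref{fw}, \eqref{dw}, and Hilbert's inequality, $\sum_{k\le T+2}w_k^2+\sum_{k=2}^{T+1}|k\Delta w_k|^2\lesssim1$. Since $w=f$ at $T+1$ and $T+2$, summation by parts yields
\[\sum_{k\le T+1}k|\nabla w_k|^2=(T+1)w_{T+2}\nabla w_{T+1}-w_1\nabla w_1-\sum_{k=2}^{T+1}w_k(k\Delta w_k+\nabla w_{k-1})\lesssim1.\]
Substituting \eqref{fw} for $v'$ in $Av'$ and applying Cauchy--Schwarz, we find
\[|\langle(2A+1)v',f\rangle|\lesssim\eta+\sum_{k\le T+1}\big(|(Af)_k|+|(Aw)_k|\big)|f_k|\lesssim\eta.\]
Lemma \ref{kernel} also gives $|((1-2A)Bv'')_k|\lesssim k^{\alpha/2}Z$, so that $|\langle(2A+1)v',Bv''\rangle|\lesssim Y$. On the rows $k\le M$ we have $Qv'=f-Bv''$. Hence \eqref{virial} shows that $\langle Ev',v'\rangle\to D_\alpha$.

Let $v_*$ be a weak limit point of $v'$. Since $E$ is compact, $\langle Ev_*,v_*\rangle=D_\alpha$, while $\|v_*\|_{\ell^2}\le1$. This is impossible for $\alpha\in\mathcal A$. In general it shows that $v_*\ne0$. For each fixed $m$ we have $|(Qv')_m|\lesssim\eta+m^{\alpha/2}Y\to0$, so $Qv_*=0$. This contradicts the other hypothesis on $\alpha$.
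\end{proof}

\section{The iteration}\label{s5}

Set
\[n_j:=(1.02)^j\,\frac{\log(1/\eps)}{5\sigma},\qquad\tau_j:=e^{-\sigma n_j},\qquad N_j:=n_j^{2/\theta},\qquad\rho_j:=\eps^2\tau_j^{2.4}N_j^{-2s},\qquad c_j:=5+n_j^{-1/10}.\]
Thus $\tau_0^5=\eps$. At step $j$, the notation $x\preceq y$ means $x\le Cn_j^Cy$ with $C$ independent of $j$ and $\eps$. For small $\eps$, such factors are smaller than any fixed negative power of $\tau_j$. For $k\ge1$ define the radii
\[R_{j,-k}:=c_j\eps k^{-s},\qquad R_{j,k}:=c_j\eps k^{-s}e^{-w_j(k)},\qquad w_j(k):=\sigma\big(1-n_j^{-1/10}\big)\min\Big\{2k,\frac{8n_j+2k}5,\frac{12n_j}5\Big\}.\]

We construct functions $h_j(I)$, with frequencies $\nu^j_k:=k\partial_kh_j$, and sets of centers $\Xi_j$. Let $h_0$ be the part of $H^*$ with $\ell=0$, and let $F_0:=H^*-h_0$. Let $\mathcal R_j$ be the set of harmonics, balanced or not, such that
\[\sum_kk|\ell_k|\le n_j^{1.9},\qquad\ell_k\ne0\text{ for some }k\le n_{j+1},\qquad\sum_{k>n_{j+1}}|\ell_k|\le4n_j^{1/5}.\]
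Put $\Xi_0=\Xi_0':=\prod_k[0,4a_k^2]$ and
\[\begin{aligned}
\Xi_j'&:=\{\xi\in\Xi_j:\ |\ell\cdot\nu^j(\xi)|\ge\eps^2\tau_j^{2.1}\text{ for all }\ell\in\mathcal R_j\}&&(j\ge1),\\
\Xi_{j+1}&:=\{\xi\in\Xi_0:\ \dist_*(\xi,\Xi_j')<\rho_{j+1}\}&&(j\ge0).
\end{aligned}\]
Let $\|\cdot\|_j$ be the norm \eqref{norm} with parameters $N_j,\rho_j,\Xi_j,R_j$. For $k\le N_j$ we have $R_{j,k}R_{j,-k}\ge25\max\{a_k^2,\rho_j\}$, so Lemma \ref{lie} applies. Finally, let
\[\mathcal U_j:=\{u\in X:\ |u_k|\le c_ja_k\text{ for all }k,\ \dist_*(I(u),\Xi_j)<\rho_j\}.\]
For $u\in\mathcal U_j$ and either sign of $k$, we have $|u_k|e^{-\sigma k}\le R_{j,k}$. Therefore
\begin{equation}\label{shift}
|u^\ell|\le R_j^\ell\exp\Big(\sigma\sum_kk\ell_k\Big).
\end{equation}
In particular, a series of balanced harmonics is bounded on $\mathcal U_j$ by its norm.

\begin{prop}\label{kam}
For small $\eps$ and every $j\ge0$ there is a real low Hamiltonian $\chi_j$, with flow $\Phi_j^\zeta$, such that the following holds. Write $\Phi^{(j)}:=\Phi_0^1\circ\dots\circ\Phi_{j-1}^1$.
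\begin{enumerate}
\item[(A)] On $\mathcal U_j$ we have $H^*\circ\Phi^{(j)}=h_j+F_j$, where $F_j$ contains only nonzero balanced harmonics. If $j\ge1$, then $\|F_j\|_j\le\eps^4\tau_j^{4.7}$.
\item[(B)] With centers restricted to $\Xi_j'$, $\|\chi_j\|_j\le2\eps^2\tau_j^{2.6}$. If $|u_k|\le c_{j+1}a_k$ for all $k$ and $\dist_*(I(u),\Xi_j')<\rho_j/16$, then $\Phi_j^\zeta(u)\in\mathcal U_j$ for complex $|\zeta|\le\tau_j^{-0.1}$, and
\[|\Phi_j^\zeta(u)_k-u_k|\le|\zeta|\tau_j^{0.19}|k|^{-1-\delta}a_k,\qquad\|I(\Phi_j^\zeta(u))-I(u)\|_*\le|\zeta|\tau_j^{0.19}\rho_j.\]
\item[(C)] The function $g_j:=h_{j+1}-h_j$ is holomorphic and bounded by $\eps^4\tau_j^{4.89}$ on the set $\dist_{N_j}(I,\Xi_j')<\rho_j/16$.
\end{enumerate}
\end{prop}

We first record what (C) implies for the frequencies.

\begin{lem}\label{freq}
Assume (C) for all indices less than $j$, and let $\xi\in\Xi_j$. Then $|\partial_kh_j(\xi)-k^\alpha|\lesssim\eps^2$ for all $k$, and
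\begin{equation}\label{var}
|\partial_kh_j(I)-\partial_kh_j(\xi)|\lesssim\|I-\xi\|_{N_j}\qquad\text{if }k\le N_j,\ \|I-\xi\|_{N_j}<\rho_j.
\end{equation}
If $\xi'\in\Xi_j$ differs from $\xi$ only in the $m$th coordinate, then for all $k$
\begin{equation}\label{hess}
\frac{\partial_kh_j(\xi)-\partial_kh_j(\xi')}{\xi_m-\xi'_m}=-(km)^{-\alpha/2}Q_{km}+O\big(\tau_0^{0.07}(km)^{-2\beta}\big).
\end{equation}
\end{lem}

\begin{proof}
A monomial divisible by $I_k$, $k\le N$, has two entries of modulus at most $N$. For such a monomial, the product in Proposition \ref{nf}(b) extends over all entries. Summing, we get $|\partial_k(h_0-H_2)(I)|\lesssim\|I\|_N$ for $k\le N$ and $\|I\|_N\le c$. With the Schwarz lemma, this proves the first two assertions for $h_0$. By (b) with $N=1$, a monomial of $h_0$ of degree $q\ge6$ which is divisible by $I_kI_m$ has coefficient at most $C^q(km)^{-2\beta}$. Together with (a), this proves \eqref{hess} for $h_0$, with error $O(\eps^2(km)^{-2\beta})$.

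For $i<j$, all points in question lie within $C\rho_{i+1}\ll\rho_i$ of $\Xi_i'$ for $\|\cdot\|_{N_i}$. At such points $I,I'$,
\begin{equation}\label{g}
|\partial_kg_i(I)|\le\eps^2\tau_i^{2.48},\qquad|\partial_kg_i(I)-\partial_kg_i(I')|\le\tau_i^{0.08}\varpi_{N_i}(k)\|I-I'\|_{N_i}.
\end{equation}
Indeed, Cauchy's estimate bounds $\partial_kg_i$ by $C\eps^4\tau_i^{4.89}\rho_i^{-1}\varpi_{N_i}(k)$ on the $\rho_i/64$-neighborhood of $\Xi_i'$. This gives the first bound, and also the second when $\|I-I'\|_{N_i}\gtrsim\rho_i$. Otherwise apply the Schwarz lemma on the line through $I$ and $I'$. Now sum over $i$, using $\varpi_{N_i}(k)\le N_i^{2\beta}k^{-2\beta}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{kam}]
A nonzero balanced harmonic has at least two entries, so for the monomials of $F_0$ the product in Proposition \ref{nf}(b) again extends over all entries. Since $\sum_kR_{0,k}\lesssim\eps$ and $\|I\|_K\lesssim\eps^2$ on the relevant domains, the part of $F_0$ of degree $q$ has norm at most $(C\eps)^q$. In particular, $\|F_0\|_0\lesssim\eps^4$. We proceed by induction, omitting the index $j$ from the parameters and writing $+$ for $j+1$.

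\emph{Step 1: the homological equation.} For $j\ge1$, let $\Lambda$ be the set of nonzero balanced $\ell$ with $K(\ell)\le N$ and $b(\ell)\le n^{6/5}$ which satisfy at least one of the following conditions:
\begin{itemize}
\item some entry has modulus at most $n_+$;
\item at most two entries have the sign of the entry of largest modulus.
\end{itemize}
Note that $\Lambda=-\Lambda$. Let $P=\sum u^\ell f_\ell$ be the part of $F_j$ with $\ell\in\Lambda$. For $j=0$, let $P$ consist instead of the quartic terms of $F_0$ with $K(\ell)\le N$.

Let $\ell$ occur in $P$, and let $\xi\in\Xi_j'$. If Lemma \ref{phase} applies to $\ell$ or $-\ell$, then $|\ell\cdot\nu^j(\xi)|\ge(c-C\eps^2)S(\ell)\gtrsim1$ by Lemma \ref{freq}. This is always so for $j=0$, by part (2) of Lemma \ref{phase}. Otherwise some entry has modulus at most $n_+$, and in the notation of that lemma $d<b$ and $K(\ell)\lesssim b^{p/\alpha}\le n^{9/5}$. All entries but two then have total modulus $2b+d\le3n^{6/5}$. Hence $\ell\in\mathcal R_j$. In every case, \eqref{var} gives
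\[|\ell\cdot\nu^j(I)|\ge\tfrac12\eps^2\tau^{2.1}\qquad\text{for }\dist_N(I,\Xi_j')<\rho.\]
Define $\chi_j:=\sum u^\ell f_\ell(I)/(i\ell\cdot\nu^j(I))$, the sum being over the terms of $P$. Then $\{h_j,\chi_j\}=-P$ and $\|\chi_j\|_j\le2\eps^2\tau^{2.6}$. For $j=0$ we have the better bound $\|\chi_0\|_0\lesssim\eps^4$.

\emph{Step 2: the flow.} Let $|u_k|\le(1-1/n)c_ja_k$ for all $k$, and $\dist_*(I(u),\Xi_j')<\rho/4$. Write $\chi_j=\sum u^\ell\chi_\ell$ and let $e_k$ be the $k$th unit harmonic. For $k\ge1$,
\[\dot u_{-k}=-ik\sum_\ell\big(\ell_k^+u^{\ell-e_k}\chi_\ell+u^\ell u_{-k}\partial_k\chi_\ell\big).\]
The first term occurs only for $k\le N$. By \eqref{shift} and $R_kR_{-k}\ge\rho$,
\[\ell_k^+|u^{\ell-e_k}|\preceq e^{-\sigma k}R^\ell/R_k\le c_ja_kR^\ell/\rho.\]
With Cauchy's estimate for the second term, we obtain
\[|\dot u_{-k}|\preceq k\varpi_N(k)a_k\|\chi_j\|_j/\rho\preceq\tau^{0.2}k^{-1-\delta}a_k.\]
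Since $\chi_j$ is real, the same bound for $\dot u_k$ follows by passing to $u^*$. Also $|\dot I_k|\preceq\|\chi_j\|_j\preceq\tau^{0.2}\rho$ for $k\le N$, and $\dot I_k=0$ for $k>N$. Integration proves (B). In particular, $\Phi_j^1$ maps $\mathcal U_{j+1}$ into $\mathcal U_j$.

\emph{Step 3: the new terms.} The transformed Hamiltonian is $h_j$ plus the expression \eqref{new}, with $F=F_j$ and $\chi=\chi_j$. Apply Lemma \ref{lie} with $t=1/n$ and centers $\Xi_j'$. The sum over $m\ge1$ in \eqref{new} has primed norm
\[\preceq\rho^{-1}\|\chi_j\|_j\|F_j\|_j\preceq\eps^4\tau^{4.9},\]
also when $j=0$. Let $g_j$ be its part with $\ell=0$. This proves (C). The primed norm dominates $\|\cdot\|_{j+1}$, and $\tau_+^{4.7}=\tau^{4.794}$. It therefore remains to show that
\begin{equation}\label{rest}
\|F_j-P\|_{j+1}\le\tfrac12\eps^4\tau_+^{4.7}.
\end{equation}

For $j=0$, the terms of degree at least five contribute $O(\eps^5)=O(\eps^4\tau^5)$. By Proposition \ref{nf}(c), each remaining quartic term has $b\ge n^2$. It thus has two positive entries, both at least $n^2$. These terms contribute $O(\eps^4\tau_+^{4.78})$, and \eqref{rest} follows.

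\emph{Step 4: the remaining terms for $j\ge1$.} Put $\kappa:=\tau_+/\tau$. The definition of $w_j$ gives $w_+(k)-w(k)\gtrsim n^{-1/10}\min\{k,n\}$, and
\[e^{w(k)-w_+(k)}\le\kappa^{1.59}\quad(k\ge n_+),\qquad e^{w(k)-w_+(k)}\le\kappa^{2.39}\quad(k\ge2n_+).\]
Moreover, $c_{j+1}/c_j\le1-cn^{-1/10}$. Hence $R_+^\ell\le\kappa^{4.77}R^\ell$ in each of the following cases:
\begin{enumerate}
\item[(i)] $\ell$ has three entries $\ge n_+$, or two entries $\ge2n_+$;
\item[(ii)] $|\ell|>n^{6/5}$;
\item[(iii)] the positive entries other than the largest one sum to more than $n^{6/5}$.
\end{enumerate}
Indeed, in case (ii) the gain is $e^{-cn^{1.1}}$. The same is true in case (iii) unless (i) holds, since the entries in question are then less than $3n$.

Let $\ell\notin\Lambda$ be nonzero and balanced, and suppose that (i)--(iii) all fail. Then $b(\ell)\le n^{6/5}$. We claim that $K(\ell)>N$. Otherwise all entries have modulus greater than $n_+$, and at least three have the sign of the largest one, so that $b(\ell)>2n_+$. There are at least two entries of the opposite sign. If there are exactly two, both have modulus at least $S(\ell)-K(\ell)>2n_+$. Whichever sign is positive, (i) holds, a contradiction.

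Thus $K:=K(\ell)>N$. The largest positive entry is at least $K-n^{6/5}\ge2n_+$, so $R_+^\ell\le\kappa^{2.39}R^\ell$. Each point $I$ of the new domain satisfies $\|I-\xi\|_K<4\rho_+$ for some $\xi\in\Xi_j'$. The Schwarz lemma yields
\begin{equation}\label{schwarz}
R_+^\ell|f_\ell(I)|\le8\kappa^{4.79}R^\ell\sup|f_\ell|+R^\ell|f_\ell(\xi)|,
\end{equation}
where the supremum is taken over the old domain.

To estimate $f_\ell(\xi)$, let $F_j^K$ be the part of $F_j$ whose harmonics have largest index $K$. All previous generators have harmonics supported below $K$, so $F_j^K=F_0^K\circ\Phi^{(j)}$. On $\mathcal U_0$, a monomial of degree $q$ is bounded by $(6\eps)^qe^{-2\sigma S}\prod_i|k_i|^{-s}$. Since $S\ge K$ for the monomials of $F_0^K$, Proposition \ref{nf}(b) and (c) give
\[|F_j^K|\lesssim\eps^4e^{-2\sigma(K+K^\theta)}\qquad\text{on }\mathcal U_j.\]
Choose $u\in\mathcal U_j$ with $I(u)=\xi$ and $u_k=c_ja_k$ for each entry $k$ of $\ell$. This is possible because $\xi_k\le4a_k^2$. Then $R^\ell\le|u^\ell|e^{2\sigma S(\ell)}$. The number $u^\ell f_\ell(\xi)$ is a Fourier coefficient of $F_j^K$ with respect to the rotations $u_{\pm k}\mapsto e^{\pm i\varphi_k}u_{\pm k}$, which preserve $\mathcal U_j$. Therefore
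\[R^\ell|f_\ell(\xi)|\lesssim\eps^4e^{-2\sigma(K^\theta-n^{6/5})}.\]
As (ii) fails, there are at most $(2K+1)^{n^{6/5}}$ such harmonics for each $K$. Since $K^\theta\ge n^2$, the last terms in \eqref{schwarz} sum to at most $\eps^4e^{-\sigma n^2}$. Altogether,
\[\|F_j-P\|_{j+1}\le\kappa^{4.77}\eps^4\tau^{4.7}+\eps^4e^{-\sigma n^2},\]
which implies \eqref{rest}.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{s6}

For $u_0\in\mathcal B_\eps$, put $u^0:=\Psi^{-1}(u_0)$ and $\xi^j:=I(u^j)$. As long as $\xi^j\in\Xi_j'$, define $u^{j+1}:=\Phi_j^{-1}(u^j)$. By \eqref{psi} and Proposition \ref{kam}(B),
\begin{equation}\label{disp}
|u^j_k-\widehat u_0(k)|\le\tfrac12\eps^{1/30}|k|^{-1-\delta}a_k,
\end{equation}
and $\xi^{j+1}\in\Xi_{j+1}$, because $\tau_j^{0.19}\rho_j<\rho_{j+1}$. Call $u_0$ \emph{good} if $\xi^j\in\Xi_j'$ for every $j$. This is a Borel condition, since $\Xi_j$ is relatively open in $\Xi_0$ and $\Xi_j'$ is relatively closed in $\Xi_j$.

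\subsection{The measure estimate}
Let $\widehat\PP$ be the uniform product measure on the polydisc with radii $\widehat a_k:=(1+\eps^{1/30}k^{-1-\delta})a_k$. We have $\prod_k(\widehat a_k/a_k)^2\le2$. We claim that for every Borel set $\mathcal Z$ of action vectors,
\begin{equation}\label{liouville}
\PP(u^j\text{ is defined and }\xi^j\in\mathcal Z)\le2\,\widehat\PP(I\in\mathcal Z).
\end{equation}
Indeed, suppose that a measure is at most $C$ times the uniform measure on a polydisc. Apply an injective volume-preserving map of finitely many coordinates, with values in a larger polydisc. The image measure is at most $CC'$ times the uniform measure on the larger polydisc, where $C'$ is the product of the ratios of the areas of the discs. By Liouville's theorem, this applies to $(\Psi_L\circ\dots\circ\Psi_1)^{-1}$, with the enlargement given by \eqref{psi}. It passes to $\Psi^{-1}$ by weak convergence. Next, the map $u^0\mapsto u^j$ fixes the actions of index greater than $N_j$. For fixed values of these actions, it is injective and volume-preserving in the modes $k\le N_j$. The same observation and Fubini's theorem give \eqref{liouville}.

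Fix $j\ge1$ and $\ell\in\mathcal R_j$. Take $v$ and $m$ from Proposition \ref{twist}, with $n=n_{j+1}$. If $\xi,\xi'\in\Xi_j$ differ only in the $m$th coordinate, then \eqref{hess} and $2\beta=\alpha/2+1+\delta$ give
\[\frac{\ell\cdot(\nu^j(\xi)-\nu^j(\xi'))}{\xi_m-\xi'_m}=-m^{-\alpha/2}\Big[(Qv)_m+O\Big(\tau_0^{0.07}m^{-1-\delta}\sum_kk^{-1-\delta}|v_k|\Big)\Big].\]
For small $\eps$, the error is at most half of the main term, and the right-hand side has modulus at least $n_j^{-C}$. Thus each line in the $m$th coordinate direction meets $\{\xi\in\Xi_j:|\ell\cdot\nu^j(\xi)|<\eps^2\tau_j^{2.1}\}$ in a set of diameter $\preceq\eps^2\tau_j^{2.1}$. Under $\widehat\PP$ the actions are independent, and $I_m$ is uniform on an interval of length at least
\[a_m^2\ge\eps^2\tau_j^{2.04}e^{-C\sqrt{n_j}}.\]
The standard bound for the number of partitions of an integer gives $\#\mathcal R_j\le e^{Cn_j^{0.95}}$. Hence $\widehat\PP(I\in\Xi_j\setminus\Xi_j')\le\tau_j^{0.055}$. By \eqref{liouville}, the probability that $u_0$ is not good is $O(\eps^{0.011})$.

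We also require that
\begin{equation}\label{lower}
|\widehat u_0(k)|>\eps^{1/30}k^{-1-\delta}a_k\text{ for all }k\ge1,\qquad|\widehat u_0(k)|\ge a_k/2\text{ for infinitely many }k.
\end{equation}
This fails with probability $O(\eps^{1/15})$. The total excluded probability is at most $\eps^{1/100}$.

\subsection{The invariant torus}
Let $u_0$ be good and satisfy \eqref{lower}. For $\varphi\in\T^\N$, write $(e^{i\varphi}u)_{\pm k}:=e^{\pm i\varphi_k}u_{\pm k}$ and set
\[U_j(\varphi):=\Phi^{(j)}(e^{i\varphi}u^j).\]
By Proposition \ref{kam}(B), the function
\[\zeta\longmapsto\Phi^{(j)}\circ\Phi_j^\zeta\big(e^{i\varphi}\Phi_j^{-\zeta}(u^j)\big)\]
is holomorphic for $|\zeta|<\tau_j^{-0.1}$ and bounded by $6\eps$ in $X$. Its values at $0$ and $1$ are $U_j(\varphi)$ and $U_{j+1}(\varphi)$. The Schwarz lemma gives $\|U_{j+1}(\varphi)-U_j(\varphi)\|_X\le12\eps\tau_j^{0.1}$. Thus $U_j$ converges uniformly to a map $U_\infty$ with continuous coordinates, and $U_\infty(0)=u^0$.

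By \eqref{var} and \eqref{g}, we have $|\nu_k^{j+1}(\xi^{j+1})-\nu_k^j(\xi^j)|\lesssim k\eps^2\tau_j^{2.4}$ for $k\le N_j$. Hence $\nu_k:=\lim_j\nu_k^j(\xi^j)$ exists, with the same rate of convergence. Each fixed harmonic $\ell\ne0$ belongs to $\mathcal R_j$ for large $j$, so
\[|\ell\cdot\nu|\ge\eps^2(\tau_j^{2.1}-C_\ell\tau_j^{2.4})>0.\]
The frequencies are therefore rationally independent.

Fix $k$ and $\varphi$, and put $y_j:=u_k\circ\Phi^{(j)}$. Repeated use of Lemma \ref{lie} gives $\|y_j\|_j\lesssim\eps$, and $y_j$ is low once $N_j\ge|k|$. Let $z^j(t):=e^{i(\varphi+\nu^j(\xi^j)t)}u^j$, which is a trajectory of $h_j$, and let $v^j:=\Phi^{(j)}(z^j)$. By (A),
\[\dot v^j_k=\{y_j,h_j\}(z^j)=\{u_k,H^*\}(v^j)-\{y_j,F_j\}(z^j).\]
By Lemma \ref{lie} with $\chi=y_j$ and by \eqref{shift}, the last term has modulus $\preceq e^{\sigma|k|}\|F_j\|_j/\rho_j$, which tends to zero. The series $\{u_k,H^*\}$ converges absolutely and uniformly on $\|u\|_X\le7\eps$, so it is continuous there under coordinatewise convergence. Passing to the limit in the integrated equation, we see that $U_\infty(\varphi+\nu t)$ solves the Hamiltonian equation for $H^*$.

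Set $U:=\Psi\circ U_\infty$. Then $U(\varphi+\nu t)$ solves \eqref{eq} for every $\varphi$, and $U(0)=u_0$. Smooth solutions are unique by the $L^2$ estimate for differences, so $u(t)=U(\nu t)$. From \eqref{psi}, (B), and \eqref{disp},
\begin{equation}\label{final}
|U(\varphi)_k-e^{i\varphi_k}\widehat u_0(k)|\le\eps^{1/30}k^{-1-\delta}a_k,\qquad k\ge1.
\end{equation}
This proves assertion (2). It also shows that $|\widehat u(t,k)|\le2a_k$ for all $k$ and, by \eqref{lower}, that $|\widehat u(t,k)|\ge a_k/4$ for infinitely many $k$. This proves (1).

The map $U$ has continuous coordinates bounded by $2a_k$, so it is continuous into $G^{\sigma,0}$. Suppose that $U(\varphi)=U(\varphi')$. Uniqueness and the density of $\{\nu t\}$ in $\T^\N$ show that $U$ is invariant under translation by $\varphi'-\varphi$. By \eqref{lower} and \eqref{final}, $\int_{\T^\N}U(\psi)_ke^{-i\psi_k}\,d\psi\ne0$ for every $k$. Hence $\varphi_k=\varphi_k'$ for every $k$. This proves (3) and completes the proof of Theorem \ref{main}. \qed

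\end{document}
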